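\documentclass[11pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsfonts,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\newcommand{\tM}{\widetilde M}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}

\title{$3$-Manifolds as Spectra of Dedekind Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Arithmetic topology treats a closed oriented $3$-manifold as if it had a ring of integers. We construct such a ring. It is a Dedekind domain whose primes are knots, whose class group is the first homology group, whose finite extensions are branched covers, and whose \'etale cohomology is the cohomology of the manifold. Its residue fields are pseudo-finite, and it determines the manifold up to homeomorphism.
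\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal O_F$ be the ring of integers of a number field $F$. Artin and Verdier have shown that the \'etale cohomology of $\Spec(\mathcal O_F)$ satisfies a duality like that of a closed oriented $3$-manifold, see \cite{Maz}. This led Mazur, Kapranov, Reznikov, and Morishita to a dictionary in which primes correspond to knots, the class group to the first homology group, and field extensions to branched covers, see \cite{Rez} and \cite{Mori}.

The dictionary suggests theorems, but each of them has to be proved anew after translation. For instance, Hecke's theorem that the different is a square in the class group was translated by Sawin and Shusterman \cite{SS} into the vanishing modulo $2$ of the branch divisor of a cover of $3$-manifolds. Both statements have since been derived from Wu formulas, an arithmetic one and a topological one, see \cite{CSZ}. Similarly, for suitable infinite links standing in for the set of all primes, there is a Chebotarev theorem \cite{McM}, a class field theory \cite{Mih, NU}, and a profinite group that imitates an absolute Galois group \cite{GUW}. None of these works has a ring or a field on the topological side.

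In this work we supply the ring, so that the entries of the dictionary become isomorphisms. Our manifolds are connected and oriented, our links are tame, and $C(M)$ is the ring of continuous complex-valued functions on $M$. By a prime of a Dedekind domain $A \subset C(M)$ we mean a maximal ideal. For a prime $\p$ and a finite set of primes $\Sigma$ we put
\[
K_\p = \{x \in M : f(x) = 0 \ \text{for every} \ f \in \p\}, \qquad K_\Sigma = \bigcup_{\p \in \Sigma} K_\p,
\]
and we denote by $\Cl_\Sigma(A)$ the ray class group of modulus $\prod_{\p \in \Sigma} \p$. Recall that a perfect field is pseudo-finite if its absolute Galois group is $\widehat \Z$ and every geometrically integral variety over it has a rational point. By \cite{Ax} these are exactly the infinite fields that satisfy every first order sentence true in all finite fields.

\begin{thm} \label{Main}
For every closed $3$-manifold $M$ there exists a countable Dedekind domain $A \subset C(M)$, with field of fractions $F$, such that the following holds for every finite set of primes $\Sigma$.
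\begin{enumerate}
\item The sets $K_\p$ are disjoint oriented knots. Every oriented link in $M \setminus K_\Sigma$ is isotopic in $M \setminus K_\Sigma$ to a union of such knots.
\item The field $A/\p$ is pseudo-finite, and its absolute Galois group is $\widehat \pi_1(K_\p)$.
\item Sending $\q$ to $[K_\q]$ defines an isomorphism $\Cl_\Sigma(A) \cong H_1(M \setminus K_\Sigma, \Z)$, so in particular $\Cl(A) \cong H_1(M,\Z)$. The quotient of $A^\times$ by its maximal divisible subgroup is $H^1(M,\Z)$.
\item Finite extensions $E/F$ unramified outside $\Sigma$ correspond to covers $\pi \colon \tM \to M$ branched at most over $K_\Sigma$, so that
\[
\pi_1^{\mathrm{\acute et}}(\Spec(A) \setminus \Sigma) \cong \widehat \pi_1(M \setminus K_\Sigma).
\]
The integral closure of $A$ in $E$ is a subring of $C(\tM)$ that again has properties (1)--(5). Its primes $\q$ above $\p$ correspond to the components of $\pi^{-1}(K_\p)$. The ramification index of $\q$ is that of $\pi$ along $K_\q$, and the residue degree of $\q$ is the degree of $K_\q \to K_\p$.
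\item The cohomology of a constructible \'etale sheaf on $\Spec(A) \setminus \Sigma$ is the cohomology of the associated sheaf on $M \setminus K_\Sigma$.
\end{enumerate}
\end{thm}

Thus Artin reciprocity for $A$ is the Hurewicz theorem, and Artin--Verdier duality for $A$ is Poincar\'e duality. The group $\varprojlim_\Sigma \widehat\pi_1(M \setminus K_\Sigma)$, which is the group of \cite{GUW} for our link, is the absolute Galois group of the field $F$. The $3$-sphere gives a ring that plays the role of $\Z$.

\begin{cor} \label{Sphere}
There exists a principal ideal domain $\mathcal Z$, whose field of fractions has no nontrivial unramified extension, with the following properties. The integral closure of $\mathcal Z$ in any finite extension satisfies Theorem \ref{Main} for some closed $3$-manifold. Every closed $3$-manifold arises in this way from a cubic extension ramified at one prime. For distinct primes $(p), \q$ of $\mathcal Z$ the power residue symbol is
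\[
\left(\frac{p}{\q}\right)_n = \exp\left(\frac{2\pi i}{n} \operatorname{lk}(K_{(p)}, K_\q)\right).
\]
\end{cor}

The profinite fundamental group does not determine a closed $3$-manifold, as lens spaces show. The ring does. The proof of this uses a recent preprint of Xu \cite{Xu}, on which nothing else in the paper depends.

\begin{thm} \label{Rigid}
If the rings that we associate to closed $3$-manifolds $M$ and $M'$ are isomorphic as abstract rings, then $M$ and $M'$ are homeomorphic.
\end{thm}

By Theorem \ref{Main}, the branch divisor of $\pi$ is the class of an actual different, so the oriented case of \cite{SS} is literally Hecke's theorem for $A$. In the last section we deduce it from the reciprocity law for the Brauer group of $F$, as one would for a global field.

The ring $A$ depends on choices and has infinite transcendence degree over $\mathbb Q$. We do not equip its primes with norms, and it has no wild ramification, so we make no claim about the parts of the dictionary that involve these.

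Dense Noetherian subrings of rings of continuous functions were used by L{\o}nsted \cite{Lon} and Swan \cite{Swan} to realize vector bundles by projective modules. Our $A$ is a henselization, along a generic map from $M$, of a polynomial ring in infinitely many variables. It has dimension one because a generic $3$-manifold misses every subvariety of complex codimension two that is defined over $\overline{\mathbb Q}$. The opposite problem, of realizing the Galois group of a given field by a topological space, is treated by Kucharczyk and Scholze \cite{KS}.

\section{Henselian rings of functions}

Let $k$ be the algebraic closure of $\mathbb Q$ in $\C$, let $M$ be a closed $3$-manifold, and let $A \subset C(M)$ be a $k$-subalgebra. For $x \in M$ we denote by $\p_x$ the kernel of evaluation at $x$.

For an affine $A$-scheme $X$ of finite type, let $X_M$ be the set of pairs $(x,\xi)$, where $x \in M$ and $\xi \colon \mathcal O(X) \to \C$ is a homomorphism extending evaluation at $x$. A choice of generators for $\mathcal O(X)$ embeds $X_M$ in $M \times \C^n$, and we give it the induced topology. Continuous sections of $X_M \to M$ are the same as $A$-algebra homomorphisms $\mathcal O(X) \to C(M)$. Since a simple root of a polynomial depends continuously on the coefficients, an \'etale morphism $X \to X'$ induces a local homeomorphism $X_M \to X'_M$.

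We say that $A$ is a \emph{model} of $M$ if it is a Dedekind domain and satisfies the following conditions.
\begin{enumerate}
\item[(A1)] The ring $A$ is dense in $C(M)$ for the uniform norm.
\item[(A2)] If $A'$ is an \'etale $A$-algebra, every $A$-algebra homomorphism $A' \to C(M)$ takes values in $A$.
\item[(A3)] If $\p_x \neq 0$ and $t \in \p_x \setminus \p_x^2$, there is a topological chart $(w,s)$ around $x$, with values in $\C \times \mathbb R$, in which $t = uw$ for a continuous nowhere vanishing function $u$.
\end{enumerate}
It suffices to check (A3) for one $t$, since the ratio of two choices is continuous and nonzero near $x$.

\begin{prop} \label{Null}
Suppose that $A$ satisfies (A1) and (A2). Then every maximal ideal of $A$ is of the form $\p_x$, and every nonempty open subset of $M$ contains a zero of a nonzero element of $A$.
\end{prop}

\begin{proof}
An ideal with no common zero contains elements $f_1, \dots, f_r$ with no common zero. For $g_i \in A$ close to $\overline{f_i}$ the function $f = \sum f_i g_i$ vanishes nowhere, so (A2) applied to $A[1/f]$ shows that $f$ is a unit. This proves the first claim. For the second, take a small disk in the open set, and use (A1) to find an element of $A$ with winding number $1$ along its boundary.
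\end{proof}

From now on $A$ is a model of $M$. The next statement is proved by the usual tubular neighborhood argument.

\begin{prop} \label{Approx}
Let $X$ be a smooth affine $A$-scheme. Every continuous section $\sigma$ of $X_M \to M$ is a uniform limit of elements of $X(A)$ that are homotopic to $\sigma$ through sections.
\end{prop}

\begin{proof}
Embed $X$ as a closed subscheme of $\mathbb A^n_A$. As $X$ is smooth and affine, its tangent bundle has a complement in the trivial bundle of rank $n$. Let $N \subset X \times \mathbb A^n$ be the total space of such a complement. The morphism
\[
\psi \colon N \to \mathbb A^n_A, \qquad \psi(\xi, v) = \xi + v,
\]
is \'etale along the zero section, hence on an affine open neighborhood $N^\circ$ of it. The local homeomorphism $N^\circ_M \to M \times \C^n$ is injective on the compact set $\sigma(M)$, so it maps a neighborhood of this set homeomorphically onto a neighborhood of its image.

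Using (A1), take $a \in A^n$ close to $\sigma$. The straight line homotopy from $\sigma$ to $a$ lifts to $N^\circ_M$. It ends in a continuous section for the \'etale $A$-scheme $\psi^{-1}(a) \cap N^\circ$, which is an $A$-point by (A2). Projecting to $X$ gives the required point and homotopy.
\end{proof}

\begin{cor} \label{Knot}
The ring $A$ has infinitely many primes, and the sets $K_\p$ are disjoint knots. They can be oriented so that every nonzero $f \in A$ has winding number $v_\p(f)$ along a positive meridian of $K_\p$.
\end{cor}

\begin{proof}
We have $K_\p = \{x : \p_x = \p\}$, so these closed sets are disjoint, and they are nonempty by Proposition \ref{Null}. The zero set of a nonzero $f \in A$ is the union of $K_\p$ over the finitely many primes containing $f$. It follows from (A3) that $K_\p$ is a locally flat closed $1$-manifold, and that a uniformizer $t \in \p \setminus \p^2$ has winding number $\pm 1$ along a meridian. We choose the orientation that makes it $1$. The second part of Proposition \ref{Null} shows that there are infinitely many primes.

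It remains to see that $K_\p$ is connected. Let $K$ be one of its components, and let $Z$ be the zero set of $t$. The $A$-scheme defined by
\[
h(1-h) = ty
\]
in the variables $h,y$ is smooth, because $(1-2h)^2 + 4ty = 1$ on it. Any continuous $h_0$ that equals $0$ near $K$ and $1$ near $Z \setminus K$ is part of a continuous solution. By Proposition \ref{Approx} there is a solution in $A$ with $|h - h_0| < 1/2$. Then $h$ equals $0$ on $K$ and $1$ on $Z \setminus K$. Since $h$ vanishes at a point of $K_\p$ it lies in $\p$, so $K_\p = K$ as required.
\end{proof}

We call $A$ \emph{full} if for every finite $\Sigma$, every oriented knot in $M \setminus K_\Sigma$ is isotopic in $M \setminus K_\Sigma$ to some $K_\p$. The same then holds for links: move one component at a time by an ambient isotopy, and add the resulting prime to $\Sigma$.

\begin{prop} \label{Class}
For every finite $\Sigma$, sending $\q$ to $[K_\q]$ defines an isomorphism $\Cl_\Sigma(A) \cong H_1(M \setminus K_\Sigma, \Z)$. The natural map $A^\times \to H^1(M,\Z)$ is surjective, and its kernel is the maximal divisible subgroup.
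\end{prop}

\begin{proof}
Put $\m = \prod_{\p \in \Sigma} \p$ and $L = K_\Sigma$. The group $\Cl_\Sigma(A)$ classifies pairs $(P,u)$ of an invertible $A$-module and a generator of $P/\m P$, with $\q$ corresponding to $(\q^{-1}, 1)$. Such a pair gives a complex line bundle on $M$ with a nowhere vanishing section over $L$, and thus a relative Chern class in
\[
H^2(M,L;\Z) \cong H_1(M \setminus L, \Z).
\]
By Corollary \ref{Knot} the class of $(\q^{-1},1)$ is $[K_\q]$. Note that $P$ is dense in the space of continuous sections of its line bundle, by (A1).

Every line bundle on $M$ is the image of a continuous idempotent matrix of rank one. These matrices form a smooth affine scheme, so by Proposition \ref{Approx} the bundle comes from some $P$. Approximating a given nowhere vanishing section over $L$ by an element of $P$, we get surjectivity.

Suppose that the class of $(P,u)$ vanishes. Then $u$ extends to a nowhere vanishing continuous section $\sigma$ over $M$. Lift $u$ to $p \in P$. The section $\sigma - p$ is a limit of sections vanishing near $L$, and each of these has the form $\sum f_i \tau_i$ where the $f_i$ generate $\m$ and the $\tau_i$ are continuous sections. Hence $\sigma - p$ is a limit of elements of $\m P$, so $u$ has a lift to $P$ that vanishes nowhere. This lift generates $P$ at every prime, which gives injectivity.

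Finally, $H^1(M,\Z)$ is the group of homotopy classes of maps $M \to \C^\times$, so $A^\times$ surjects onto it by (A1) and Proposition \ref{Null}. An element of the kernel has a continuous logarithm, so by (A2) it has roots of all orders in the kernel. As $H^1(M,\Z)$ has no nonzero divisible subgroup, we are done.
\end{proof}

\section{Finite extensions of a model}

Let $F$ be the field of fractions of $A$, let $E/F$ be a finite extension, and let $B$ be the integral closure of $A$ in $E$. It is a Dedekind domain, finite and projective over $A$. We put
\[
\tM = (\Spec B)_M,
\]
a compact Hausdorff space with a finite-to-one surjection $\pi \colon \tM \to M$. Elements of $B$ define continuous functions on $\tM$. The map $B \to C(\tM)$ is injective, because every nonzero ideal of $B$ contains a nonzero element of $A$.

\begin{prop} \label{Ext}
The space $\tM$ is a closed $3$-manifold, $\pi$ is a branched cover, and $B$ is a model of $\tM$, which is full if $A$ is. For a prime $\q$ of $B$ above $\p$, the ramification index of $\pi$ along $K_\q$ is that of $\q$, and the degree of $K_\q \to K_\p$ is the residue degree of $\q$.
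\end{prop}

\begin{proof}
Fix $x \in M$, and let $A^{\mathrm{sh}}$ be the strict henselization of $A$ at the geometric point given by evaluation at $x$. Its elements define germs of continuous functions at $x$. If $\p_x = 0$ then $B \otimes_A A^{\mathrm{sh}}$ is a product of copies of $A^{\mathrm{sh}}$. Otherwise, since the residue characteristic is zero, we have
\begin{equation} \label{Local}
B \otimes_A A^{\mathrm{sh}} \cong \prod_{y \in \pi^{-1}(x)} A^{\mathrm{sh}}[T]/(T^{e_y} - t),
\end{equation}
where $t$ is a uniformizer at $\p_x$, and $e_y$ is the ramification index of the prime of $B$ that vanishes at $y$. In both cases the decomposition is defined over an \'etale neighborhood, so it describes $\tM$ over a neighborhood of $x$.

In the first case $\pi$ is a trivial covering near $x$. In the second, write $t = uw$ as in (A3) and put $\widetilde w = T/u^{1/e_y}$. Then $(\widetilde w, s)$ is a chart around $y$, in which $\pi(\widetilde w, s) = (\widetilde w^{e_y}, s)$. A uniformizer of $B$ at $y$ is $T$ times a unit of the corresponding factor of \eqref{Local}. Hence $\tM$ is a manifold, which we orient using $\pi$, the ramification indices are as claimed, and $B$ satisfies (A3). The points of $K_\q$ above $x \in K_\p$ are the extensions to $B/\q$ of an embedding $A/\p \to \C$, so their number is the residue degree.

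To check (A1), take $g \in C(\tM)$ and $\varepsilon > 0$. The $k$-algebra $B$ separates the points of each fiber of $\pi$, so for each $x$ some $b \in B$ satisfies $|b - g| < \varepsilon$ on $\pi^{-1}(x)$, and thus over a neighborhood of $x$. We glue finitely many such $b$ using a partition of unity on $M$, and then approximate the partition of unity by elements of $A$.

To check (A2), let $Y$ be an affine \'etale $B$-scheme, and let $\sigma$ be a continuous section of $Y_{\tM} \to \tM$. The Weil restriction $X = \operatorname{Res}_{B/A} Y$ is affine and \'etale over $A$, see \cite[Section 7.6]{BLR}. A point of $X_M$ above $x$ is a point of the $B$-scheme $Y$ with values in $B \otimes_{A,x} \C$. As $Y$ is \'etale, we may replace this algebra by its reduction $\prod_{y \in \pi^{-1}(x)} \C$, so such a point is the same as a section of $Y_{\tM}$ over $\pi^{-1}(x)$. Thus $\sigma$ defines a set-theoretic section $\tau$ of $X_M \to M$.

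Let $\tau'$ be a continuous local section through $\tau(x)$. The evaluation morphism $X \times_A B \to Y$ turns it into a continuous section $\sigma'$ of $Y_{\tM}$ that agrees with $\sigma$ on $\pi^{-1}(x)$. Two sections of a local homeomorphism agree on an open set, and $\pi$ is proper, so $\tau = \tau'$ near $x$. Hence $\tau$ is continuous, and by (A2) for $A$ it lies in $X(A) = Y(B)$. This proves (A2) for $B$. Applying it to $B[T]/(T^2 - T)$ we see that every idempotent of $C(\tM)$ lies in the domain $B$, so $\tM$ is connected.

Suppose that $A$ is full, and let $\widetilde K$ be a knot in the complement of finitely many primes of $B$. Let $\Sigma$ consist of the primes below these, and of the ramified primes. After a small isotopy, $\pi$ embeds $\widetilde K$ in $M \setminus K_\Sigma$. An ambient isotopy of $M \setminus K_\Sigma$ carries $\pi(\widetilde K)$ to some $K_\p$, and its lift carries $\widetilde K$ to some $K_\q$, as required.
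\end{proof}

For a finite set of primes $\Sigma$, the open subscheme $U = \Spec(A) \setminus \Sigma$ is affine, and $U_M = M \setminus K_\Sigma$.

\begin{prop} \label{Covers}
The functor $Y \mapsto Y_M$ is an equivalence from finite \'etale $U$-schemes to finite covering spaces of $M \setminus K_\Sigma$.
\end{prop}

\begin{proof}
The functor commutes with taking the fiber at a point, and it preserves connectedness by Proposition \ref{Ext}. It is therefore fully faithful, and we need to show that every connected finite covering $N$ of $M \setminus K_\Sigma$ lies in its essential image.

Suppose first that $\Sigma$ is empty and that $N$ is Galois with group $G$. Embed $G$ in $\SL_n(k)$. The associated $\SL_n(\C)$-bundle on $M$ is trivial because $\SL_n(\C)$ is $2$-connected, so $N$ is the pullback of $\SL_n(\C) \to \SL_n(\C)/G$ by a continuous map. The variety $\SL_n/G$ is smooth and affine, so by Proposition \ref{Approx} this map is homotopic to an $A$-point. Pulling back $\SL_n \to \SL_n/G$ along that point gives the required scheme.

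In general, let $e$ be the order of the monodromy group of $N$. Choose a nonzero $f \in A$ with $v_\p(f) = 1$ for all $\p \in \Sigma$, and let $\pi \colon \tM \to M$ be the cover attached to $F(f^{1/e})$. It has ramification index $e$ along $\pi^{-1}(K_\Sigma)$, so the pullback of $N$ extends to an unbranched covering of $\tM$. By the previous case, this pullback becomes trivial on the cover attached to a further finite extension $E'$, which we may take to be Galois over $F$.

Let $\Sigma' \supset \Sigma$ be a finite set containing the primes that ramify in $E'$. Over $M \setminus K_{\Sigma'}$ the covering $N$ is a quotient of the one attached to $E'$, so it is attached to a subfield $E$ of $E'$. The meridians of the primes in $\Sigma' \setminus \Sigma$ act trivially on $N$, so $E$ is unramified at these primes by Proposition \ref{Ext}. Since $\pi_1(M \setminus K_{\Sigma'}) \to \pi_1(M \setminus K_\Sigma)$ is surjective, the covering of $M \setminus K_\Sigma$ attached to $E$ is $N$.
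\end{proof}

\begin{prop} \label{Residue}
For every prime $\p$, the functor $Y \mapsto Y_M$ is an equivalence from finite \'etale schemes over $\kappa = A/\p$ to finite covering spaces of $K = K_\p$. The field $\kappa$ is pseudo-finite.
\end{prop}

\begin{proof}
The field $\kappa$ is a dense subring of $C(K)$, and its nonzero elements vanish nowhere. Given a finite extension of $\kappa$, lift the minimal polynomial of a generator to a monic polynomial over $A$. This defines an extension of $F$ with a single prime $\q$ above $\p$, whose residue field is the given one. The associated covering of $K$ is $K_\q$, which is connected. So the functor preserves connectedness and is fully faithful. If $a \in \kappa$ has winding number $1$ along $K$, the polynomials $T^n - a$ give all the connected finite coverings of $K$. This proves the equivalence, and shows that the absolute Galois group of $\kappa$ is $\widehat \Z$.

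By \cite[Theorem 11.2.3]{FJ} it remains to find a rational point on every geometrically integral curve $X$ over $\kappa$. After shrinking $X$, it is finite \'etale over the complement $D \subset \mathbb A^1_\kappa$ of the roots of a monic separable polynomial. The discriminant of this polynomial vanishes nowhere on $K$, so $D_M \to K$ is a fiber bundle, and $X_M \to D_M$ is a finite covering. The fibers of $X_M \to K$ are integral complex curves, hence connected, so this fibration over a circle has a continuous section.

Approximate the image of that section in $D_M$ by some $a \in D(\kappa)$. The straight line homotopy lifts to $X_M$, so the covering of $K$ associated to the fiber of $X$ over $a$ has a section. By the equivalence just proved, this fiber has a rational point, as required.
\end{proof}

The orientation of $K_\p$ singles out a generator of the absolute Galois group of $A/\p$, which we call Frobenius. For $\p \notin \Sigma$ its image in $\widehat\pi_1(M \setminus K_\Sigma)$ is the conjugacy class of $K_\p$.

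The functor $Y \mapsto Y_M$ on affine \'etale $A$-schemes preserves finite limits and coverings, so it defines a morphism of topoi $\epsilon$ from $M$ to $\Spec(A)_{\mathrm{\acute et}}$. The stalk of $\epsilon^* \mathcal F$ at $x$ is the stalk of $\mathcal F$ at the geometric point given by evaluation at $x$. The following proof is patterned on that of Artin's comparison theorem for smooth complex varieties, see \cite[Expos\'e XI]{SGA}.

\begin{prop} \label{Cohom}
The map $\Z/n\Z \to R\epsilon_* \Z/n\Z$ is an isomorphism for every $n \geq 1$. For every constructible sheaf $\mathcal F$ on $U$ we have $H^i(U, \mathcal F) \cong H^i(M \setminus K_\Sigma, \epsilon^* \mathcal F)$ for all $i$.
\end{prop}

\begin{proof}
A connected affine \'etale $A$-scheme $Y$ is an open subscheme of $\Spec(B)$ for some finite extension of $F$. Thus $Y_M$ is a link complement, so it is connected, which settles degree zero. We have to show that for $i > 0$, every class $c \in H^i(Y_M, \Z/n\Z)$ vanishes on an \'etale neighborhood of any given closed point $\q$ of $Y$. By Proposition \ref{Ext} we may replace $A$ by $B$, and assume that $Y = U$.

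For $i = 1$ this follows from Proposition \ref{Covers}. For $i \geq 3$ it suffices to remove a prime other than $\q$, making the manifold noncompact. For $i = 2$ we use the exact sequence
\begin{equation} \label{Localization}
H^2(M, \Z/n\Z) \to H^2(M \setminus K_\Sigma, \Z/n\Z) \to \bigoplus_{\p \in \Sigma} \Z/n\Z \to H^3(M, \Z/n\Z) = \Z/n\Z,
\end{equation}
in which the second arrow evaluates a class on the tori around the knots $K_\p$, and the third arrow is the sum.

Choose $f \in A \setminus \q$ with $v_\p(f) = 1$ for all $\p \in \Sigma$, and let $\tM$ be the cover attached to $F(f^{1/n})$. It is unramified above $\q$, and each torus around the preimage of $K_\Sigma$ maps to its image with degree $n$. Hence the pullback of $c$ extends to $\tM$. As $H^3(\tM, \Z)$ is torsion-free, the extension is the reduction of an integral class. By Proposition \ref{Class} this is the Chern class of an invertible module, which is free on a Zariski neighborhood of a prime above $\q$. This proves the first assertion, and with it the second one for constant sheaves.

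By \cite[Expos\'e IX, Proposition 2.14]{SGA}, a constructible sheaf on $U$ embeds in a finite direct sum of sheaves $g_* \Z/n\Z$, where $g \colon Y \to U$ is finite and $Y$ is integral and normal. It thus has a resolution by such sums, so it suffices to treat $g_* \Z/n\Z$. Pushforward by $g$ is exact on both sides, and commutes with $\epsilon^*$ as one sees on stalks, so we are reduced to the constant sheaf on $Y$. If $g$ is dominant then $Y$ is open in the spectrum of a model, a case we have just treated. Otherwise $Y$ is the spectrum of a finite extension of a residue field, and $Y_M$ is a circle. Both sides then vanish above degree $1$, and they agree in degrees $0$ and $1$ by Proposition \ref{Residue}.
\end{proof}

We obtain the reciprocity law for the Brauer group of $F$.

\begin{cor} \label{Brauer}
For every $n \geq 1$ the boundary maps to $H^3_\p(\Spec(A), \Z/n\Z) \cong \Z/n\Z$, followed by the sum, form an exact sequence
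\[
0 \to H^2(F, \Z/n\Z) \to \bigoplus_\p \Z/n\Z \to \Z/n\Z \to 0.
\]
\end{cor}

\begin{proof}
Proposition \ref{Cohom} identifies the localization sequence of $U \subset \Spec(A)$ with \eqref{Localization}. We pass to the limit over $\Sigma$. The first arrow becomes zero, since every class in $H^2(M, \Z/n\Z)$ is the reduction of the Chern class of an invertible module.
\end{proof}

\section{Proof of Theorem \ref{Main}}

In view of Corollary \ref{Knot} and Propositions \ref{Class}, \ref{Ext}, \ref{Covers}, \ref{Residue}, and \ref{Cohom}, it suffices to construct a countable full model of $M$.

Fix a smooth structure on $M$. We choose a sequence $z_1, z_2, \dots$ that is dense in $C^\infty(M, \C)$, and such that for every $n$ the map
\[
\phi_n = (z_1, \dots, z_n) \colon M \to \C^n
\]
is transverse to $V(\C)$ for every smooth locally closed subvariety $V$ of $\mathbb A^n_k$. There are countably many such $V$, so by Thom's transversality theorem these sequences form a residual subset of the Fr\'echet space $C^\infty(M,\C)^{\mathbb N}$.

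Put $R_n = k[Z_1, \dots, Z_n]$ and $R = \bigcup_n R_n$, and map $R$ to $C(M)$ by sending $Z_i$ to $z_i$. Since $M$ has dimension less than $4$, the image of $\phi_n$ misses every subvariety of $\mathbb A^n_k$ of codimension at least $2$. This has two consequences.
\begin{enumerate}
\item[(a)] For every $x \in M$, the kernel of evaluation at $x$ on $R_n$ is either zero or generated by an irreducible polynomial.
\item[(b)] For an irreducible $P \in R_n$, the image of $\phi_n$ misses the singular locus of $\{P = 0\}$, and $0$ is a regular value of the function $P$ on $M$. Its zero set $Z(P)$ is thus a possibly empty link.
\end{enumerate}
It follows from (b) that $R \to C(M)$ is injective, so we view $R$ as a subring.

We call a subring $S \subset C(M)$ a \emph{stage} over $R_n$ if it contains $R_n$ and is \'etale over it. As $M$ is connected and $S$ is smooth over $k$, a stage is a domain. The image of any $R_n$-algebra homomorphism from an \'etale $R_n$-algebra to $C(M)$ is a stage. Indeed, the homomorphism factors through one connected factor, and this factor is a domain algebraic over $R_n$, so each of its nonzero ideals contains a nonzero element of $R_n$. Taking tensor products, we see that any two stages are contained in a stage over $R_N$ for every large $N$.

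Let $A$ be the union of all the stages. It is a domain algebraic over $R$, hence countable, and it satisfies (A1) because it contains the $z_i$. An \'etale $A$-algebra is obtained by base change from an \'etale algebra over some stage, and the image of the latter under a homomorphism to $C(M)$ over that stage is again a stage. So $A$ satisfies (A2). By Proposition \ref{Null} it is not a field, and every maximal ideal is of the form $\p_x$.

Suppose that $\p_x \neq 0$. Then $\p_x$ contains a nonzero element of $R$, and thus an irreducible $P \in R_n$. By (a) we have $\p_x \cap R_N = (P)$ for every $N \geq n$. For a stage $S$ over $R_N$, the localization of $S$ at $\p_x \cap S$ is a local ring of an \'etale algebra over $(R_N)_{(P)}$ at a prime above $(P)$, so it is a discrete valuation ring with uniformizer $P$. Every nonzero element of $A_{\p_x}$ is therefore a unit times a power of $P$, and $A_{\p_x}$ is a discrete valuation ring as well.

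We claim that $\p_x$ is constant as $x$ varies in a component $K$ of $Z(P)$. For $S$ as above, evaluation maps $K$ continuously to the complex points of the hypersurface $\{P = 0\}$ of $\Spec(S)$. By (b) the image lies in the smooth locus, where the irreducible components of this hypersurface are disjoint. The prime $\p_x \cap S$ has height one, so it is the ideal of the component through the image of $x$. As $K$ is connected, the claim follows.

Consequently $P$ lies in only finitely many maximal ideals of $A$. Every nonzero element of $A$ divides a nonzero element of $R$, so it too lies in only finitely many. A domain with this property, whose localizations at maximal ideals are discrete valuation rings, is a Dedekind domain. By (b), condition (A3) holds with $t = w = P$. So $A$ is a model.

To see that it is full, let $K$ be an oriented knot in $M \setminus K_\Sigma$, which we may assume to be smooth. Choose an oriented tubular neighborhood $D^2 \times K$ disjoint from $K_\Sigma$, and extend its projection to $D^2 \subset \C$ to a smooth function on $M$. Some $z_i$ is so close to this function in the $C^1$ topology that its zero set in $D^2 \times K$ is a single curve isotopic to $K$, with winding number $1$ along the meridian. This curve is a component of the zero set of $z_i$, so by Corollary \ref{Knot} it is $K_\p$ for some $\p$, with the correct orientation. This proves Theorem \ref{Main}.

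For Corollary \ref{Sphere}, let $\mathcal Z$ be a countable full model of $S^3$. It is a principal ideal domain by Proposition \ref{Class}, and has no nontrivial unramified extension by Proposition \ref{Covers}. Every closed $3$-manifold is a cover of $S^3$ of degree $3$ branched over a knot, see \cite{Hil} and \cite{Mon}, and by fullness we may take this knot to be some $K_\p$. Propositions \ref{Ext} and \ref{Covers} then give the cubic extension. Finally, the Frobenius at $\q$ acts on $p^{1/n}$ by continuation along $K_\q$. The function $p$ vanishes only on $K_{(p)}$ and winds once along its meridian, so its winding number along $K_\q$ is the linking number, as desired.

\section{Proof of Theorem \ref{Rigid}}

Let $A$ and $A'$ be full models of $M$ and $M'$ that are isomorphic as rings. We use the following results.
\begin{enumerate}
\item[(i)] A closed $3$-manifold contains a hyperbolic knot \cite{Mye}. The orbifold with cone angle $2\pi/n$ along this knot is hyperbolic for all large $n$ \cite{Thu}.
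\item[(ii)] If $N, N'$ are closed $3$-manifolds with $\widehat\pi_1(N) \cong \widehat\pi_1(N')$ and $N$ is hyperbolic, then so is $N'$ \cite{WZ1, WZ2}.
\item[(iii)] A smooth action of a finite group on a closed hyperbolic $3$-manifold is conjugate to an isometric one \cite{DL}.
\item[(iv)] Lattices in $\operatorname{PSL}_2(\C)$, possibly with torsion, are isomorphic if their profinite completions are \cite[Theorem 1.2]{Xu}.
\end{enumerate}

By (i) and fullness there are a prime $\p$ of $A$ and an integer $n$ for which the orbifold $O$, with underlying space $M$ and cone angle $2\pi/n$ along $K_\p$, is hyperbolic. Let $\p'$ be the corresponding prime of $A'$, and define $O'$ in the same way using $M'$ and $K_{\p'}$. By Propositions \ref{Ext} and \ref{Covers}, the profinite completion of the orbifold fundamental group of $O$ is the Galois group of the maximal extension of $F$ that is unramified outside $\p$ and has ramification indices dividing $n$. This description involves only the ring and the prime, so
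\begin{equation} \label{Orb}
\widehat\pi_1^{\mathrm{orb}}(O) \cong \widehat\pi_1^{\mathrm{orb}}(O').
\end{equation}

By Selberg's lemma, $O$ has a finite Galois cover by a closed hyperbolic manifold $N$. It is attached to a Galois extension of $F$ unramified outside $\p$, with ramification index $n$ at $\p$. The corresponding extension of the field of fractions of $A'$ gives a finite Galois cover of $O'$ by a closed manifold $N'$. The manifolds $N$ and $N'$ have isomorphic models, so $\widehat\pi_1(N) \cong \widehat\pi_1(N')$ by Proposition \ref{Covers}. Hence $N'$ is hyperbolic by (ii), and $O'$ is hyperbolic by (iii).

It follows from \eqref{Orb} and (iv) that $O$ and $O'$ have isomorphic fundamental groups. By Mostow rigidity they are isometric, so their underlying spaces $M$ and $M'$ are homeomorphic, as desired.

\section{The different}

Let $A$ be a model of $M$, and let $B$ be its integral closure in a finite extension $E/F$. The residue characteristics are zero, so the different is
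\[
\mathcal D_{E/F} = \prod_\q \q^{e_\q - 1}.
\]
Its image under $\Cl(B) \cong H_1(\tM, \Z)$ is $\sum_\q (e_\q - 1)[K_\q]$, whose reduction modulo $2$ is the branch divisor of \cite{SS}. If $A$ is full, every cover of $M$ branched over a link arises in this way after an isotopy. The following is thus equivalent to the theorem of \cite{SS} for oriented manifolds. We prove it using trace forms, in the manner of \cite{KnS}. The proof applies without change to tame covers of projective curves over finite fields of odd characteristic.

\begin{prop}
The class of $\mathcal D_{E/F}$ in $\Cl(B)$ is a square.
\end{prop}

\begin{proof}
It suffices to show that $\chi(\mathcal D_{E/F}) = 1$ for every homomorphism $\chi \colon \Cl(B) \to \{\pm 1\}$. By Propositions \ref{Class} and \ref{Covers} there is an $\alpha \in E^\times$, with even valuation at every prime, such that $\chi(\q) = 1$ if and only if $\alpha$ is a square in the completion $E_\q$. In the Witt ring of $F$ put
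\[
Q = \Tr_{E/F} \langle \alpha \rangle - \Tr_{E/F} \langle 1 \rangle + \langle 1, -N_{E/F}(\alpha) \rangle.
\]
This form has even rank and trivial signed discriminant, so it has a Clifford invariant in $H^2(F, \Z/2\Z)$. The residue of this invariant at $\p$ is the signed discriminant of the second residue form of $Q$. The last summand does not contribute, since $N_{E/F}(\alpha)$ has even valuation.

Fix a uniformizer $t$ at $\p$, and a prime $\q$ above $\p$ with ramification index $e$. We have $E_\q = F'(T)$ with $T^e = ut$, where $F'/F_\p$ is unramified and $u$ is a unit of $F'$. Up to squares, $\alpha$ is a unit $\alpha_\q$ of $F'$. In the basis $1, T, \dots, T^{e-1}$ we see that $\Tr_{E_\q/F'} \langle \alpha_\q \rangle$ is Witt equivalent to $\langle e\alpha_\q \rangle$ for odd $e$, and to $\langle e\alpha_\q, e\alpha_\q ut \rangle$ for even $e$. Taking the trace from $F'$ commutes with residues, so the second residue form of $Q$ is
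\[
\sum_{\substack{\q \mid \p \\ e_\q \ \text{even}}} \Tr_{(B/\q)/(A/\p)} \big( \langle e_\q u \alpha_\q \rangle - \langle e_\q u \rangle \big).
\]
The signed discriminant of the summand at $\q$ is the norm of $\alpha_\q$ from $B/\q$ to $A/\p$. As $A/\p$ has absolute Galois group $\widehat \Z$, this norm is a square if and only if $\alpha_\q$ is. The residue at $\p$, viewed in $\{\pm 1\}$, is therefore $\prod_{\q \mid \p} \chi(\q)^{e_\q - 1}$. By Corollary \ref{Brauer} the product of all the residues is $1$, as desired.
\end{proof}

\end{document}
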